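\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defthm}[thm]{Definition/Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\wh}{\widehat}

\title[Connection coefficients and Stokes data]{Connection coefficients and Stokes data for $q$-difference systems in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
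\begin{document}
\begin{abstract}
We solve the Riemann-Hilbert-Birkhoff problem for compatible systems of linear $q$-difference equations with rational coefficients in any number of variables, for $0<|q|<1$. No regularity or genericity is assumed. The systems are classified by finite families of filtered vector bundles on an abelian variety, indexed by the chambers of a fan. For regular systems the data reduce to connection matrices. Hence elliptic solutions of root system analogs of dynamical Yang-Baxter equations come from essentially unique systems of quantum Knizhnik-Zamolodchikov type. We also obtain a Riemann-Hilbert description of all holonomic modules over the quantum torus.
\end{abstract}
\maketitle

\section{Introduction}

The Riemann-Hilbert correspondence allows one to construct a system of differential equations from its monodromy. It was used in this way in the construction of the hypergeometric functions associated to root systems \cite{HO,He}. For $q$-difference equations the monodromy is replaced by connection coefficients. Stokman \cite{St} computed them for the basic Harish-Chandra series, building on work of Frenkel and Reshetikhin \cite{FR} and of Cherednik \cite{Ch} on quantum Knizhnik-Zamolodchikov (KZ) equations. The answer has a rigid form. There is a matrix of one variable theta functions for each wall of a Weyl chamber, and these matrices satisfy dynamical Yang-Baxter type equations.

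This raises three questions. Does every compatible system of $q$-difference equations have data of this kind? Do the data determine the system? Which data occur? In one variable these questions form Birkhoff's generalized Riemann problem \cite{Bi}. We answer them in any number of variables, for all systems with rational coefficients. Irregular systems have to be included, since the bispectral system solved by the basic Harish-Chandra series is already irregular.

The rest of the introduction states the results. Subsections \ref{ssdata} and \ref{ssasym} introduce the systems and their asymptotics. The main theorem is in Subsection \ref{ssRH}, where earlier work is also discussed. Subsections \ref{ssconn}, \ref{ssYB} and \ref{sshol} treat connection coefficients, Yang-Baxter equations and holonomic modules.

\subsection{Initial data}\label{ssdata}
Fix $q=e^\tau$ with $\Re(\tau)<0$, and put $q^r=e^{r\tau}$. Let $P$ and $\Lambda$ be lattices of rank $n$ with a nondegenerate pairing $\langle\cdot,\cdot\rangle:P\times\Lambda\to\mathbb{Q}$, and let $E=\Lambda\otimes\mathbb{R}$. The torus $T=\mathrm{Hom}(P,\C^*)$ has characters $x^\mu$ ($\mu\in P$). It contains the points $q^\nu:\mu\mapsto q^{\langle\mu,\nu\rangle}$ ($\nu\in\Lambda$). Define $u(x)\in E$ by $|x^\mu|=|q|^{\langle\mu,u(x)\rangle}$.

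The quotient $\pi:T\to A=T/q^\Lambda$ is an abelian variety, isogenous to $(\C^*/q^{\Z})^n$. Let $\cF$ be its function field. For primitive $\mu\in P$, a {\it $\mu$-fibre} is the image in $A$ of a hypersurface $\{x^\mu=c\}$.

A {\it fan} will mean a fan in $E$ defining a smooth projective toric compactification $X$ of $T$. Its cones of dimension $n$ and $n-1$ are called {\it chambers} and {\it walls}. A chamber $\gamma$ gives a chart $U_\gamma\simeq\C^n$ of $X$, with coordinates $x_1,\ldots,x_n$ that are characters of $T$. The origin of $U_\gamma$ is the {\it corner} of $\gamma$. A point $x\in T$ is near the corner when $u(x)$ is deep in $\gamma$. Put
\[
R_\gamma=\C\{x_1,\ldots,x_n\}[(x_1\cdots x_n)^{-1}].
\]

\subsection{Integrable difference equations and their asymptotics}\label{ssasym}
A {\it system} of rank $N$ is a family $C$ of matrices $C_\nu\in\GL_N(\C(T))$, $\nu\in\Lambda$, with
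\[
C_{\nu+\nu'}(x)=C_\nu(x)C_{\nu'}(q^\nu x).
\]
Let $\Sol(C)$ be the $\cF$-vector space of meromorphic $\C^N$-valued functions on $T$ with
\begin{equation}\label{system}
C_\nu(x)f(q^\nu x)=f(x)\qquad\forall\,\nu\in\Lambda .
\end{equation}
A {\it morphism} $C\to C'$ is a rational matrix $g$ such that
\begin{equation}\label{gauge}
g(x)C_\nu(x)=C'_\nu(x)g(q^\nu x)\qquad\forall\,\nu\in\Lambda .
\end{equation}
Thus the isomorphisms are the rational gauge transformations.

A {\it slope} is a quadratic form $Q$ on $E$ with rational values on $\Lambda$. Define $Q_\nu\in P\otimes\mathbb{Q}$ by $\langle Q_\nu,u\rangle=Q(u+\nu)-Q(u)-Q(\nu)$. For $\nu$ in a sublattice of finite index we have $Q_\nu\in P$, and on this sublattice
\[
t^Q_\nu(x)=q^{Q(\nu)}x^{Q_\nu}
\]
is a cocycle. Write $Q'\leq_\gamma Q$ if $Q'(u)\leq Q(u)$ for all $u\in\gamma$.

\begin{thm}\label{THM1}
For every system $C$ there is a fan such that the following holds for each chamber $\gamma$. All $C_\nu$ lie in $\GL_N(R_\gamma)$. There are $\Psi_\gamma\in\GL_N(R_\gamma)$ and a block decomposition of $\C^N$, indexed by finitely many slopes, such that in
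\[
\Psi_\gamma(x)^{-1}C_\nu(x)\Psi_\gamma(q^\nu x)
\]
\begin{enumerate}
\item the block $(Q',Q)$ vanishes unless $Q'\leq_\gamma Q$,
\item the block $(Q,Q)$ is $t_\nu^Q(x)B_Q(\nu)$ with $B_Q(\nu)$ constant, for all $\nu$ in a sublattice of finite index.
\end{enumerate}
\end{thm}
We call such a fan {\it adapted} to $C$. Its refinements are adapted as well.

\begin{rema}
Indefinite slopes occur naturally. For semisimple root system data, with rational squared root lengths, the bispectral quantum KZ equations of \cite{St} form a system in the variables $(q^z,q^\xi)$. The plane wave of the solution $\Phi_{KZ}$ in \cite[Thm.~3.4]{St} gives the slope $(z,\xi)\mapsto(\xi,w_0z)$.

The off-diagonal blocks cannot be removed in general. For example, the equations
\[
\phi(qx_1,x_2)=x_2\phi(x_1,x_2)+\frac{1}{1-qx_1},\qquad
\phi(x_1,qx_2)=x_1\phi(x_1,x_2)+\frac{1}{1-qx_2}
\]
define a system of rank two for the vector $(\phi,1)$, with slopes $-u_1u_2$ and $0$. Their only formal solution at the origin is the divergent series $\sum_{k,l\geq0}q^{-kl}x_1^kx_2^l$.
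\end{rema}

\subsection{Stokes data and the Riemann-Hilbert correspondence}\label{ssRH}
We write frames of vector bundles as row vectors. A vector bundle $\cE$ on $A$ is {\it pure of slope $Q$} if $\pi^*\cE$ has a holomorphic frame $e$ on $T$ with
\begin{equation}\label{standard}
e(q^\nu x)=t^Q_\nu(x)\,e(x)B(\nu),\qquad B(\nu)\hbox{ constant},
\end{equation}
for all $\nu$ in a sublattice of finite index. Such a frame is called {\it standard}. After an isogeny a pure bundle becomes a line bundle tensored with a flat bundle, so it is semi-homogeneous in the sense of Mukai \cite{Mu}.

\begin{defi}
A $\gamma$-filtered bundle is a vector bundle $\cE$ on $A$ with subbundles $\cE_{\leq Q}$, indexed by a finite set of slopes, such that
\begin{enumerate}
\item locally on $A$ there is a holomorphic decomposition $\cE=\bigoplus_Q\mathcal{G}_Q$ with $\cE_{\leq Q}=\bigoplus_{Q'\leq_\gamma Q}\mathcal{G}_{Q'}$,
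\item $\gr_Q\cE=\cE_{\leq Q}/\cE_{<Q}$ is pure of slope $Q$, where $\cE_{<Q}=\sum_{Q'<_\gamma Q}\cE_{\leq Q'}$.
\end{enumerate}
\end{defi}
Let $s\neq0$ be a rational section of $\cE$ and let $u\in\gamma$. Define $\deg_u(s)$ as the least $c$ for which $s$ is a section of $\sum_{Q(u)\leq c}\cE_{\leq Q}$. In a local decomposition,
\[
\deg_u(s)=\max\{Q(u)\mid s_Q\not\equiv0\}.
\]
The degrees determine the filtration, since $s$ lies in $\cE_{\leq Q}$ if and only if $\deg_u(s)\leq Q(u)$ on $\gamma$. A $\gamma$-filtered bundle is also $\gamma'$-filtered for a chamber $\gamma'\subseteq\gamma$ of a finer fan, with the same local decompositions and the same degrees.

\begin{defi}\label{defStokes}
A Stokes datum consists of a finite dimensional $\cF$-vector space $V$, a fan, and for each chamber $\gamma$ a $\gamma$-filtered bundle $\cE_\gamma$ whose space of rational sections is $V$. Whenever $\gamma\cap\gamma'$ is a wall with primitive normal $\mu\in P$, we require that
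\begin{enumerate}
\item[(a)] $\cE_\gamma=\cE_{\gamma'}$ outside finitely many $\mu$-fibres, called exceptional,
\item[(b)] $\cE_\gamma$ and $\cE_{\gamma'}$ define the same function $\deg_u$ for $u\in\gamma\cap\gamma'$.
\end{enumerate}
A morphism is an $\cF$-linear map $V\to V'$ that does not increase any $\deg_u$ and maps $\cE_\gamma$ into $\cE'_\gamma$ for all chambers of a common refinement of the two fans.
\end{defi}
These are finitely many algebraic data on $A$. Refining the fan does not change a Stokes datum up to isomorphism.

\begin{defthm}\label{THM2}
Let $C$ be a system of rank $N$ with an adapted fan. Then $\Sol(C)$ has dimension $N$ and is a Stokes datum in the following way. The bundle $\cE_\gamma$ is the sheaf of solutions that are holomorphic near the corner of $\gamma$. For $0\neq f\in\Sol(C)$, $\nu\in\Lambda$ and almost all $x\in T$,
\begin{equation}\label{growth}
\deg_\nu(f)=\lim_{k\to\infty}\frac{\log|f(q^{k\nu}x)|}{k^2\log|q|^{-1}} .
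\end{equation}
\end{defthm}

The following theorem is the main result.

\begin{thm}\label{THM3}
{\bf (i)} The functor $\Sol$ is an equivalence from the category of systems to the category of Stokes data.\\
{\bf (ii)} Every Stokes datum is realized by a system to which its fan is adapted, and whose matrices $C_\nu$ are holomorphic and invertible on $T$ outside the preimages of the exceptional fibres.
\end{thm}

For $n=1$ there are two chambers and the wall conditions are empty. In that case the theorem collects known results. Regular equations were treated by Birkhoff \cite{Bi} and Sauloy \cite{Sau}, see also \cite{BaG}. The slope filtration goes back to Adams \cite{Ad} and to Birkhoff and Guenther \cite{BiG}. The irregular classification is due to van der Put and Reversat \cite{PR} and to Ramis, Sauloy and Zhang \cite{RSZ}.

For $n\geq2$, holonomic $q$-difference systems were studied by Aomoto \cite{Ao} and Sabbah \cite{Sab}. Results on the existence of meromorphic solutions and on the position of the poles go back to these papers, and we claim no novelty for those two consequences of our theorems. Praagman \cite{Pr} studied formal decompositions of commuting additive difference operators. Connection matrices are known for important families \cite{FR,Ch,St,AO}. To our knowledge no classification of systems of arbitrary rank was known for $n\geq2$, even in the regular case.

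Several ideas are borrowed from differential equations. Theorem \ref{THM1} plays the role of the theorem of Kedlaya and Mochizuki on good formal structures \cite{Ke,Mo}. The filtrations by growth are modelled on the Stokes filtrations of Deligne and Malgrange. The lattice in Subsection \ref{sslattice} is an analog of Malgrange's canonical lattice \cite{Ma}.

Theorem \ref{THM1} is proved in Section \ref{secasym}, Theorem \ref{THM2} in Section \ref{secStokes}, and Theorem \ref{THM3} in Sections \ref{secStokes} and \ref{secinverse}. The applications below are proved in Section \ref{secappl}.

\subsection{Connection coefficients}\label{ssconn}
A system is {\it regular} if all the limits \eqref{growth} vanish. Equivalently, all its slopes are zero.

\begin{cor}\label{CORreg}
For a regular system the $\Psi_\gamma$ can be chosen such that
\begin{equation}\label{free}
C_\nu(x)\Psi_\gamma(q^\nu x)=\Psi_\gamma(x)B_\gamma(\nu)\qquad\forall\,\nu\in\Lambda ,
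\end{equation}
with representations $B_\gamma:\Lambda\to\GL_N(\C)$. They extend meromorphically to $T$, and the connection matrices $M_{\gamma\gamma'}=\Psi_\gamma^{-1}\Psi_{\gamma'}$ satisfy
\begin{enumerate}
\item $M_{\gamma\gamma'}M_{\gamma'\gamma''}=M_{\gamma\gamma''}$,
\item $M_{\gamma\gamma'}(q^\nu x)=B_\gamma(\nu)^{-1}M_{\gamma\gamma'}(x)B_{\gamma'}(\nu)$,
\item if $\gamma\cap\gamma'$ is a wall with normal $\mu$, then $M_{\gamma\gamma'}$ is holomorphic outside the preimage of finitely many $\mu$-fibres.
\end{enumerate}
Conversely, any representations $B_\gamma$ and invertible meromorphic matrices $M_{\gamma\gamma'}$ satisfying \textup{(1)--(3)} arise from a regular system, unique up to rational gauge transformation.
\end{cor}

\begin{rema}
In case (3), complete $x^\mu$ to monomial coordinates $(x',x^\mu)$ on $T$ and expand $M_{\gamma\gamma'}$ as a Laurent series in $x'$. Apply (2) with $\langle\mu,\nu\rangle=0$. It shows that each block of $M_{\gamma\gamma'}$ between generalized eigenspaces of $B_{\gamma'}$ and $B_\gamma$ is a monomial times a function of $x^\mu$ alone. So the reduction to one variable found in \cite[Thm.~1.6]{St} holds for every regular system.
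\end{rema}

\subsection{Root system analogs of dynamical Yang-Baxter equations}\label{ssYB}
Let $W_0$ be the Weyl group of a root system spanning $E$, and suppose that it preserves $\Lambda$ and $P$. Let $E_+$ be a closed Weyl chamber, with simple reflections $s_i$ and primitive wall normals $\mu_i\in P$. Call a meromorphic matrix $\Psi$ on $T$ {\it asymptotically free} if $\Psi^{\pm1}$ are holomorphic and of size $e^{O(1+|u(x)|)}$ for $u(x)$ in some translate of $E_+$.

\begin{cor}\label{CORYB}
Let $B:\Lambda\to\GL_N(\C)$ be a representation. Let $M^w$ \textup{(}$w\in W_0$\textup{)} be invertible meromorphic matrices on $T$ with
\begin{equation}\label{YB}
M^{ww'}(x)=M^w(x)M^{w'}(w^{-1}x),\qquad M^w(q^\nu x)=B(\nu)^{-1}M^w(x)B(w^{-1}\nu),
\end{equation}
such that the poles of $M^{s_i}$ lie over finitely many $\mu_i$-fibres. Then there is an asymptotically free $\Psi$ for which all the matrices
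\[
C_\nu(x)=\Psi(x)B(\nu)\Psi(q^\nu x)^{-1},\qquad C_w(x)=\Psi(x)M^w(x)\Psi(w^{-1}x)^{-1}
\]
are rational. It is unique up to left multiplication by a rational matrix.
\end{cor}
The first equation in \eqref{YB} encodes the Yang-Baxter and reflection equations for the $M^{s_i}$, and the spectrum of $B$ is the dynamical parameter. The $C_\nu$ and $C_w$ generate a rational cocycle of $W_0\ltimes\Lambda$, which is the structure underlying Cherednik's quantum affine KZ equations. The corollary thus reverses the passage from quantum KZ equations to elliptic connection cocycles made in \cite{Ch,St}.

\subsection{Holonomic modules over the quantum torus}\label{sshol}
Let $\Lambda$ be the dual lattice of $P$. The quantum torus $\mathcal{D}$ is the algebra generated by $\C[T]$ and the shifts $x\mapsto q^\nu x$. A finitely generated $\mathcal{D}$-module is {\it holonomic} if its Gelfand-Kirillov dimension is at most $n$, cf.\ \cite{Sab}. The group $\mathrm{Sp}_{2n}(\Z)$ acts on $\mathcal{D}$ by automorphisms.

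\begin{thm}\label{THM4}
{\bf (i)} The category of $\mathcal{D}$-modules that are finitely generated over $\C[T]$ is equivalent to the category of Stokes data in which all $\cE_\gamma$ are the same vector bundle.\\
{\bf (ii)} Any finitely many holonomic $\mathcal{D}$-modules become finitely generated over $\C[T]$ after twisting by one suitable element of $\mathrm{Sp}_{2n}(\Z)$.
\end{thm}
So every holonomic module, and every morphism between holonomic modules, is described by filtered vector bundles on $(\C^*/q^\Z)^n$. For $n=1$, Kontsevich and Soibelman described holonomic modules by coherent sheaves on the elliptic curve with two anti-Harder-Narasimhan filtrations. They have proposed a generalization in terms of Fukaya categories, see \cite{KS} for their programme. We do not make a comparison with Fukaya categories, and we do not compute how Stokes data change under $\mathrm{Sp}_{2n}(\Z)$.

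\section{Notations}

\subsection{Toric charts}\label{sstoric}
Put $D=X\setminus T$, and write $\cO_X(*D)$ for the sheaf of meromorphic functions with poles in $D$. Each cone $\omega$ of the fan has an affine chart $U_\omega$, and $U_\gamma\cap U_{\gamma'}=U_{\gamma\cap\gamma'}$. Two chambers containing $\omega$ are joined by a chain of adjacent chambers containing $\omega$.

A polydisc $\Delta\subset U_\gamma$ is always bounded and centred at the corner, and $\Delta^*=\Delta\cap T$. A function on $\Delta^*$ has {\it polynomial growth} if it is bounded by a constant times a power of $|x_1\cdots x_n|^{-1}$. Equivalently, it is of size $e^{O(1+|u(x)|)}$.

For a fixed chamber $\gamma$ we write $\cO=\C\{x_1,\ldots,x_n\}$ and $\wh{\cO}=\C[[x_1,\ldots,x_n]]$, and $\mathfrak{m}$ for their maximal ideals. Put $R=R_\gamma$ and $\wh R=\wh\cO[(x_1\cdots x_n)^{-1}]$. The ring $\wh R$ is faithfully flat over $R$. For an $R$-module $H$ put $\wh H=\wh R\otimes_RH$.

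We order $P\otimes\mathbb{R}$ by $\lambda\geq\lambda'$ if $\lambda-\lambda'$ is nonnegative on $\gamma$. A given finite subset of $P\otimes\mathbb{Q}$ is totally ordered for every chamber of a sufficiently fine fan. Applying this to the exponents of numerators and denominators, we can make finitely many given nonzero rational functions equal to monomials times units of $\cO$ in every chamber.

\begin{lem}\label{rational}
Let $C,C'$ be systems and let $g$ be a meromorphic matrix on $T$ satisfying \eqref{gauge}. If $g$ is meromorphic at every corner of a fan, then $g$ is rational.
\end{lem}
\begin{proof}
For $\nu$ deep in $\gamma$, the map $x\mapsto q^\nu x$ sends a given compact subset of $U_\gamma$ close to the corner. Hence $g$ is meromorphic on every $U_\gamma$, and so on the projective variety $X$.
\end{proof}

\subsection{Pure modules}
The lattice $\Lambda$ acts on $R$ and $\wh R$ by $(\sigma_\nu f)(x)=f(q^\nu x)$. A {\it difference module} over either ring is a finitely generated module with a semilinear action $\sigma$ of $\Lambda$. It is {\it pure of slope $Q$} if it has a {\it standard basis} $e$. This means that $\sigma_\nu e=t^Q_\nu\,eB(\nu)$ with $B(\nu)$ constant, for $\nu$ in a sublattice $\Lambda'$ of finite index.

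Call a finite dimensional representation $W$ of $\Lambda'$ {\it nonresonant} if no two distinct eigencharacters differ by a character $\nu\mapsto q^{\langle\mu,\nu\rangle}$, $\mu\in P$. In a standard basis we can make $B$ nonresonant by multiplying its generalized eigenspaces by monomials.

\begin{lem}\label{sub}
If $W$ is nonresonant, every $\Lambda'$-stable submodule of $R\otimes W$ is of the form $R\otimes W'$ with $W'\subseteq W$. Consequently subquotients of pure difference modules are pure, and every difference module is projective. The same holds over $\wh R$.
\end{lem}
\begin{proof}
Let $H$ be a stable submodule and let $\sum_\mu x^\mu w_\mu\in H_0=H\cap(\cO\otimes W)$. The subspaces $x^\mu W$ have pairwise disjoint spectra. Hence $x^\mu w_\mu\in H_0+\mathfrak{m}^k\otimes W$ for all $k$. By Krull's intersection theorem $x^\mu w_\mu\in H_0$. So all $w_\mu$ lie in $W'=H\cap W$, which proves the first claim.

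The second claim follows by replacing $\sigma_\nu$ with $(t_\nu^Q)^{-1}\sigma_\nu$. Taking $W=\C$ shows that $0$ and $R$ are the only stable ideals. The Fitting ideals of a difference module are stable, so the module is projective.
\end{proof}

\section{Asymptotic analysis}\label{secasym}

A system $C$ defines a semilinear action on $\C(T)^N$ by $\sigma_\nu b=bC_\nu$, where $b$ is the usual basis. By Subsection \ref{sstoric}, for a fine fan we have $C_\nu\in\GL_N(R_\gamma)$ for $\nu$ in a basis of $\Lambda$, hence for all $\nu$. Then $H_\gamma=R_\gamma^N$ is a difference module.

\subsection{The formal decomposition}
\begin{prop}\label{formal}
For a sufficiently fine fan, each $\wh H_\gamma$ is a direct sum of pure difference modules with distinct slopes.
\end{prop}
\begin{proof}
For $\lambda\in P\otimes\mathbb{R}$ and $f\in\wh R$, write $f=O(x^\lambda)$ if all exponents in $f$ are $\geq\lambda$. Use the same notation coordinatewise for elements of $\wh H=\wh H_\gamma$.

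{\it Step 1: one operator.} Let $\nu_1,\ldots,\nu_n$ be a basis of $\Lambda$, and let $\sigma$ be one of the $\sigma_{\nu_j}$. For $s\in P\otimes\mathbb{Q}$ put
\[
\wh H(s)=\{h\in\wh H\mid\hbox{for some }\lambda,\ \sigma^kh=O(x^{\lambda+ks})\hbox{ for all }k\in\Z\}.
\]
This is a $\Lambda$-stable submodule, and it does not depend on the basis used. We show that $\wh H$ is a direct sum of such submodules if the fan is fine.

A finite dimensional difference module over a field of characteristic zero containing a nonperiodic element has a cyclic vector \cite[App.~B]{HS}. Let $\phi$ be a cyclic vector for $\sigma$ in the dual of $\C(T)^N$, with relation $\sum_{i=0}^Na_i\sigma^i\phi=0$ and $a_0a_N\neq0$. Refine the fan so that in every chamber
\begin{itemize}
\item $\phi,\ldots,\sigma^{N-1}\phi$ is a basis of the dual of $H_\gamma$,
\item each nonzero $a_i$ is $x^{\alpha_i}$ times a unit of $\cO$,
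\item the vectors $(\alpha_i-\alpha_j)/(j-i)$ are totally ordered.
\end{itemize}
The map $h\mapsto(f_k)_{k\in\Z}$, $f_k=(\sigma^k\phi)(h)$, identifies $\wh H$ with the module of sequences in $\wh R$ satisfying
\begin{equation}\label{rec}
\sum_{i=0}^N\sigma^k(a_i)f_{k+i}=0\qquad(k\in\Z).
\end{equation}
The lower convex hull of the points $(i,\langle\alpha_i,u\rangle)$ has its vertices at the same indices $0=d_0<\cdots<d_p=N$ for all $u$ in the interior of $\gamma$. Put $s_l=(\alpha_{d_{l-1}}-\alpha_{d_l})/(d_l-d_{l-1})$, so that $s_1>\cdots>s_p$. Let $S_l^+$, respectively $S_l^-$, consist of the solutions such that, for some $\lambda$, $f_k=O(x^{\lambda+ks_l})$ for all $k\geq0$, respectively for all $k\leq0$. Solving \eqref{rec} for its last or its first term gives
\[
S_1^+\subseteq\cdots\subseteq S_p^+=\wh H,\qquad \wh H=S_1^-\supseteq\cdots\supseteq S_p^- .
\]

Fix $1\leq l<p$ and put $d=d_l$. For $r$ in the segment $[s_{l+1},s_l]$ we have $\alpha_i+ir\geq\alpha_d+dr$. At the midpoint $r_0$ there is no equality unless $i=d$. Write \eqref{rec} as
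\begin{equation}\label{fix}
f_{k+d}=-\sum_{i\neq d}\sigma^k(a_i/a_d)f_{k+i}.
\end{equation}
Given $f_0,\ldots,f_{d-1}$, regard \eqref{fix} for $k\geq0$ as a fixed point equation for $(f_j)_{j\geq d}$. Its right hand side preserves the bounds $f_j=O(x^{\lambda+jr})$ for each $r$ in the segment. For $r=r_0$ it is a contraction, since its linear part raises the least total degree of the series $x^{-jr_0}f_j$ by a fixed positive amount. So there is a unique solution obeying a bound with $r=r_0$. It is obtained by iteration from zero, so it also obeys a bound with $r=s_l$. Thus $f_0,\ldots,f_{d-1}$ are free coordinates on $S_l^+$. In the same way the equations with $k<0$ show that $f_d,\ldots,f_{N-1}$ are free coordinates on $S_{l+1}^-$.

Let $f^{(0)},\ldots,f^{(N-1)}$ be the corresponding basis vectors of these two modules. Then $f^{(i)}_i=1$. For $j\neq i$, $0\leq j<N$, all exponents in $f^{(i)}_j$ are $>(j-i)r_0$. Hence $\det(f^{(i)}_j)\in1+\mathfrak{m}$, and $\wh H=S_l^+\oplus S_{l+1}^-$. It follows that $\wh H=\bigoplus_l(S_l^+\cap S_l^-)$. The coordinates of $\sigma^{-k}h$ are the $\sigma^{-k}(f_{k+i})$, $0\leq i<N$. Therefore $S_l^+\cap S_l^-=\wh H(-s_l)$.

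{\it Step 2: a stable lattice.} Take a fan that works for all $\sigma_{\nu_j}$. The projections of each decomposition commute with $\Lambda$, so they preserve the other decompositions. Let $Y\neq0$ be a summand of the common refinement. It comes with a linear map $s:\Lambda\to P\otimes\mathbb{Q}$, such that $Y$ belongs to $s(\nu_j)$ for $\sigma_{\nu_j}$. Choose $m>0$ with $s(m\Lambda)\subseteq P$ and put $\theta_j=x^{-s(m\nu_j)}\sigma_{m\nu_j}$.

Let $L_0$ be the $\wh\cO$-span of a finite set of generators of $Y$. By Step 1, and since $\wh\cO$ is Noetherian, there is $\lambda\in P$ with $\theta_j^kL_0\subseteq x^\lambda L_0$ for all $j$ and all $k\in\Z$. Up to scalars the $\theta_j$ commute with each other and with monomials. Hence
\[
L=\sum_{k\in\Z^n}\theta_1^{k_1}\cdots\theta_n^{k_n}L_0\subseteq x^{n\lambda}L_0
\]
is a finitely generated $\wh\cO$-module, stable under all $\theta_j^{\pm1}$.

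The commutator of $\theta_i$ and $\theta_j$ is the scalar $q^{m^2(\langle s(\nu_i),\nu_j\rangle-\langle s(\nu_j),\nu_i\rangle)}$. Taking determinants on $L/\mathfrak{m}L\neq0$ shows that it is a root of unity, so the exponent is zero. Thus $s(\nu)=Q_\nu$ for the slope $Q(u)=\frac12\langle s(u),u\rangle$. The operators $(t_\nu^Q)^{-1}\sigma_\nu$ now define an action of $m\Lambda$ on $L$.

{\it Step 3: purity.} The eigencharacters of this action on $\mathfrak{m}^kL/\mathfrak{m}^{k+1}L$ are products of those on $L/\mathfrak{m}L$ with those of monomials of degree $k$. So a given character occurs for only finitely many $k$, and its generalized eigenspace in $L/\mathfrak{m}^kL$ stabilizes as $k\to\infty$. Since $L$ is complete, it has a finite dimensional stable subspace mapping onto $L/\mathfrak{m}L$. This subspace generates $L$ by Nakayama's lemma.

Multiplying its generalized eigenspaces by monomials gives a nonresonant stable subspace $W\subset Y$ that generates $Y$. By Lemma \ref{sub} the kernel of $\wh R\otimes W\to Y$ is generated by a subspace of $W$, so it is zero. Hence $Y$ is pure of slope $Q$.
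\end{proof}

\subsection{Convergence}
The next lemma is a version with parameters of Adams' convergence theorem.

\begin{lem}\label{conv}
Let $H$ be a stably free difference module over $R$ with $\wh H=\bigoplus_Q\wh H_Q$, where $\wh H_Q$ is pure of slope $Q$. Let $\nu\in\Lambda$ lie in the interior of $\gamma$, and let $Q$ be a slope of $\wh H$ for which $Q(\nu)$ is minimal. Then every standard basis $\wh e_Q$ of $\wh H_Q$ lies in $H$.
\end{lem}
\begin{proof}
We may replace $\Lambda$ by a sublattice of finite index and $\nu$ by a multiple. After adding a pure module of slope $Q$ we may assume that $H$ has a basis $b$.

Choose a character $z=x^\mu$ such that $a=\langle\mu,\nu\rangle$ is the positive generator of $\langle P,\nu\rangle$. Let $\cB$ be the Banach algebra of series $\sum_{\langle\lambda,\nu\rangle=0}c_\lambda x^\lambda$ with $\sum|c_\lambda|<\infty$. Since $\nu$ is interior to $\gamma$, we have
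\[
\wh R\subset\cB((z)),\qquad R=\wh R\cap\cB\{z\}[z^{-1}].
\]
The operator $\sigma_\nu$ fixes $\cB$ and sends $z$ to $q^az$.

Let $b\wh g$ be a union of standard bases of the summands of $\wh H$, including $\wh e_Q$. In this basis the operator $\theta=x^{-Q_\nu}\sigma_\nu$ has its matrix over $\cB[[z]]$, because
\[
\langle Q'_\nu-Q_\nu,\nu\rangle=2\bigl(Q'(\nu)-Q(\nu)\bigr)\geq0
\]
for all slopes $Q'$ of $\wh H$. Let $g$ be the truncation of $\wh g$ at a high power of $z$. Then $\wh g^{-1}g\equiv1$ modulo $z$. Multiplying by a truncation of $\wh g^{-1}$ shows that $g$ is invertible over $\cB\{z\}[z^{-1}]$. Hence the matrix $G(z)$ of $\theta$ in the basis $bg$ has entries in $\cB\{z\}$.

Write $\wh e_Q=bgY$ with $Y$ a matrix over $\cB[[z]]$. Then $Y(z)=G(z)Y(q^az)B^{-1}$ for a constant matrix $B$. Fix a radius at which $G$ converges absolutely, and use the corresponding $\ell^1$-norm on power series. On series divisible by $z^k$, the map $Y\mapsto G(z)Y(q^az)B^{-1}$ has norm at most $|q|^{ak}\|G\|\,\|B^{-1}\|$. This is less than one for large $k$. So the equation for the tail $\sum_{j\geq k}Y_jz^j$ has a convergent solution. The same estimate, applied to the lowest coefficient of a difference of two solutions, shows that it has only one formal solution. Hence $Y$ converges, and $gY$ has entries in $R$.
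\end{proof}

\noindent
{\bf Proof of Theorem \ref{THM1}.}
Take a fan as in Proposition \ref{formal} and let $H=H_\gamma$. Fix $\nu\in\Lambda$ in the interior of $\gamma$, and a slope $Q$ with $Q(\nu)$ minimal. By Lemma \ref{conv} and faithful flatness, $H\cap\wh H_Q$ is a pure submodule with completion $\wh H_Q$. The quotient is projective by Lemma \ref{sub}, hence stably free, and we can repeat the argument. This gives two facts.
\begin{itemize}
\item For every $c$, the module $\bigoplus_{Q(\nu)\leq c}\wh H_Q$ is the completion of a difference submodule of $H$.
\item $H$ is an iterated extension of pure modules. By Lemma \ref{sub} so are its subquotients, which are therefore free.
\end{itemize}

If $Q'\not\leq_\gamma Q$, then $Q'(\nu)>Q(\nu)$ for some interior $\nu$. Taking a finite intersection, we obtain a difference submodule $H_{\leq Q}$ with completion $\bigoplus_{Q'\leq_\gamma Q}\wh H_{Q'}$. Its quotient by $\sum_{Q'<_\gamma Q}H_{\leq Q'}$ is free, with completion $\wh H_Q$. By Lemma \ref{conv} this quotient has a standard basis. Lift it to $e_Q$ in $H_{\leq Q}$. By faithful flatness the $e_{Q'}$ with $Q'\leq_\gamma Q$ form a basis of $H_{\leq Q}$, and $e=(e_Q)_Q$ is a basis of $H$. Define $\Psi_\gamma$ by $e=b\Psi_\gamma$. \qed

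\section{The Stokes datum of a system}\label{secStokes}

\subsection{Moderate sections}
Let $\cE$ be a $\gamma$-filtered bundle. Choose a Hermitian metric and, by a partition of unity, smooth splittings $j_Q:\gr_Q\cE\to\cE_{\leq Q}$. They give a smooth decomposition of $\cE$. For $x\in T$ and $v\in\cE_{\pi(x)}$ with components $v_Q$, put
\begin{equation}\label{norm}
\|v\|_x=\sum_Q|q|^{-Q(u(x))}|v_Q| .
\end{equation}
Let $\Omega\subseteq U_\gamma$ be open. A section $s$ of $\pi^*\cE$ on $\Omega\cap T$ is {\it moderate} if $\|s(x)\|_x$ has polynomial growth near each point of $\Omega$. Let $\cN(\cE)$ be the sheaf on $U_\gamma$ of moderate holomorphic sections.

Let $\omega$ be a face of $\gamma$, possibly $\gamma$ itself. Near a point of $U_\omega$, the vector $u=u(x)$ stays at bounded distance from $\omega$. Therefore
\begin{equation}\label{compare}
Q'\leq Q\hbox{ on }\omega\quad\Longrightarrow\quad|q|^{-Q'(u)}\leq|q|^{-Q(u)}e^{O(1+|u|)}.
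\end{equation}
It follows that $\cN(\cE)$ does not depend on the choices. It may equally be defined with finitely many local holomorphic decompositions covering $A$. It is $\Lambda$-equivariant for the action $(\sigma_\nu s)(x)=s(q^\nu x)$, since $Q(u+\nu)-Q(u)$ is affine in $u$.

\begin{lem}\label{maps}
Let $\cE$ be $\gamma$-filtered and $\cE'$ be $\gamma'$-filtered, and put $\omega=\gamma\cap\gamma'$. Let $\phi:\cE\to\cE'$ be a rational map that does not increase $\deg_u$ for $u\in\omega$.\\
{\bf (i)} If $\phi$ is holomorphic, it maps $\cN(\cE)$ into $\cN(\cE')$ over $U_\omega$.\\
{\bf (ii)} Suppose that $\omega$ is a wall with normal $\mu$ and that the poles of $\phi$ lie in finitely many $\mu$-fibres. Let $p\in U_\omega$ and $c=x^\mu(p)$. Let $k\geq0$ be the order of the pole of $\phi$ along the fibre given by $c$. Then $(x^\mu-c)^k\phi$ maps $\cN(\cE)$ into $\cN(\cE')$ near $p$.
\end{lem}
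\begin{proof}
In local holomorphic decompositions the block $\mathcal{G}_Q\to\mathcal{G}'_{Q'}$ of $\phi$ vanishes unless $Q'\leq Q$ on $\omega$. The remaining blocks of $\phi$, respectively of $(x^\mu-c)^k\phi$, are bounded by compactness of $A$, respectively of the fibre. Now apply \eqref{compare}.
\end{proof}

Let $\overline e_Q$ be a standard frame of $\gr_Q\cE$. By \eqref{standard}, the matrix of $|q|^{-Q(u(x))}\overline e_Q(x)$ in a unitary frame and its inverse are of size $e^{O(1+|u(x)|)}$. So a section is moderate if and only if its coordinates in the smooth frame $\widetilde e=(j_Q\overline e_Q)_Q$ have polynomial growth.

\begin{lem}\label{frames}
On every polydisc $\Delta\subset U_\gamma$ the frames $\overline e_Q$ lift to moderate holomorphic sections $e_Q$ of $\pi^*\cE_{\leq Q}$. Any such lifts form a basis of $\cN(\cE)$ over $\cO_X(*D)$ on $\Delta$.
\end{lem}
\begin{proof}
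Such lifts differ from $\widetilde e$ by a unitriangular matrix of polynomial growth, whose inverse has polynomial growth too. A holomorphic function of polynomial growth is meromorphic along $D$. This proves the second claim.

We construct the lifts by induction on $Q$, starting on a larger polydisc and shrinking it slightly at each step. The form $\overline\partial\widetilde e_Q=(\overline\partial j_Q)\overline e_Q$ takes values in $\cE_{<Q}$. The coefficients of $\overline\partial j_Q$ with respect to the invariant forms $d\overline x_i/\overline x_i$ are bounded, so $\overline\partial\widetilde e_Q$ is moderate by \eqref{compare}. By induction
\[
\overline\partial\widetilde e_Q=\sum_{Q'<_\gamma Q}e_{Q'}\beta_{Q'},
\]
where the $\beta_{Q'}$ are matrices of $\overline\partial$-closed $(0,1)$-forms of polynomial growth. For large $k$ the forms $(x_1\cdots x_n)^k\beta_{Q'}$ extend by zero to continuous forms on the polydisc, which are closed as currents. By the Dolbeault lemma they equal $\overline\partial w_{Q'}$ on a smaller polydisc, and the $w_{Q'}$ are continuous by elliptic regularity. Take $e_Q=\widetilde e_Q-(x_1\cdots x_n)^{-k}\sum_{Q'}e_{Q'}w_{Q'}$.
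\end{proof}

\subsection{The filtered bundles of a system}\label{ssbundles}
Let $C$ be a system with an adapted fan, and let $\gamma$ be a chamber. The semigroup $\Lambda\cap\gamma$ is finitely generated and maps polydiscs into themselves. So on a small $\Delta^*$ all $C_\nu$ with $\nu\in\Lambda\cap\gamma$ are holomorphic and invertible, and so is $\Psi_\gamma$. Since $\pi(\Delta^*)=A$, these matrices define a vector bundle $\cE_\gamma$ on $A$, together with a frame $b$ of $\pi^*\cE_\gamma$ on $\Delta^*$ such that $b(q^\nu x)=b(x)C_\nu(x)$.

The meromorphic sections of $\cE_\gamma$ are the products $bf$ with $f$ a meromorphic solution of \eqref{system} on $\Delta^*$. Such a solution extends uniquely to $T$ by \eqref{system}. By GAGA, $\Sol(C)$ is the space of rational sections of $\cE_\gamma$, and it has dimension $N$.

By Theorem \ref{THM1}, the frame $e=b\Psi_\gamma=(e_Q)_Q$ makes $\cE_\gamma$ a $\gamma$-filtered bundle. Indeed, the image of $e_Q$ in $\gr_Q\cE_\gamma$ extends by \eqref{standard} to a standard frame on $T$.

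\begin{lem}\label{moderate}
Near the corner, $b$ is a basis of $\cN(\cE_\gamma)$ over $\cO_X(*D)$. The norms $|f|$ and $\|b(x)f\|_x$ on $\C^N$ agree up to factors of polynomial growth.
\end{lem}
\begin{proof}
By Lemma \ref{frames} and its proof it suffices to show that $e$ is moderate. Choose vectors $\epsilon_1,\ldots,\epsilon_n$ on the edges of $\gamma$ in the sublattice of Theorem \ref{THM1}(2). Each $x\in T$ near the corner equals $q^\nu x_0$, with $\nu\in\sum_i\Z_{\geq0}\epsilon_i$ and with $x_0$ in a fixed compact subset of $\Delta^*$. We have $e(x)=e(x_0)G_\nu(x_0)$, where $G_\nu$ is the block triangular matrix of Theorem \ref{THM1}. By \eqref{compare}, $\|e_{Q'}(x_0)\|_x\leq|q|^{-Q'(\nu)}e^{O(1+|\nu|)}$. It therefore suffices to prove that
\begin{equation}\label{block}
|G_\nu(x_0)_{Q',Q}|\leq|q|^{Q'(\nu)}e^{O(1+|\nu|)}.
\end{equation}

Choose a path $0=\eta_0,\eta_1,\ldots,\eta_l=\nu$ with steps among the $\epsilon_i$ and with $\eta_k=\frac kl\nu+O(1)$. Then $G_\nu(x_0)$ is the ordered product of the matrices $G_{\eta_{k+1}-\eta_k}(q^{\eta_k}x_0)$. Expand its block $(Q',Q)$ as a sum over weakly increasing chains of slopes from $Q'$ to $Q$. The number of terms is polynomial in $l$. Each term has fewer than $N$ off-diagonal factors, and each of these is of size $e^{O(1+|\nu|)}$.

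A run of diagonal factors of slope $Q''$ from $\eta_i$ to $\eta_j$ has size at most $|q|^{Q''(\eta_j)-Q''(\eta_i)}e^{O(1+|\nu|)}$. Since $Q''\geq_\gamma Q'$,
\[
Q''(\eta_j)-Q''(\eta_i)=\frac{j^2-i^2}{l^2}Q''(\nu)+O(1+|\nu|)\geq\frac{j^2-i^2}{l^2}Q'(\nu)-O(1+|\nu|).
\]
A term has at most $N$ runs, and their numbers $(j^2-i^2)/l^2$ add up to $1+O(1/l)$. This gives \eqref{block}.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{THM2}.}
Let $\nu\in\Lambda\cap\gamma$. For $x\in\Delta^*$ outside a proper analytic subset, Lemma \ref{moderate} and \eqref{norm} give
\[
|f(q^{k\nu}x)|=|q|^{-k^2\deg_\nu(f)}e^{O(k)} .
\]
For arbitrary $x\in T$ choose $\eta\in\Lambda$ with $q^\eta x\in\Delta^*$. For almost all $x$ the matrices $C_\eta(q^{k\nu}x)^{\pm1}$ are rational functions of a fixed positive power of $q^k$. They are therefore of size $e^{O(k)}$ as $k\to\infty$. This proves \eqref{growth}.

The right hand side of \eqref{growth} does not involve $\gamma$ or $\Psi_\gamma$. By homogeneity and continuity in $u$, the filtration of $\cE_\gamma$ is independent of $\Psi_\gamma$, and condition (b) of Definition \ref{defStokes} holds.

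For condition (a), let $\omega=\gamma\cap\gamma'$ be a wall. Then $U_\omega\simeq\C^{n-1}\times\C^*$ with coordinates $(x',x^\mu)$, and the curve $Z=\{x'=0\}$ joins the two corners. Let $\Delta,\Delta'$ be the small polydiscs used for $\gamma,\gamma'$. Choose a closed annulus $Z_0\subset Z\cap\Delta$ meeting every $\Lambda$-orbit in $Z$. Choose $\eta\in\Lambda$ with $q^\eta Z_0\subset\Delta'$. Near $Z_0$ the frames of $\cE_\gamma$ and $\cE_{\gamma'}$ differ by $C_\eta$.

Since $C_\eta\in\GL_N(R_\gamma)$, the closure in $X$ of the polar set of $C_\eta^{\pm1}$ in $T$ misses the corner of $\gamma$. It is algebraic, so it meets $Z$ in a finite set. Let $(0,c)\in Z_0$ lie outside this set. Then $C_\eta^{\pm1}$ are holomorphic on $\Omega\cap T$ for a neighbourhood $\Omega$ of $(0,c)$. Since $\Lambda\cap\omega$ contracts $x'$, the set $\pi(\Omega\cap T)$ contains the whole $\mu$-fibre given by $c$. Hence $\cE_\gamma=\cE_{\gamma'}$ near this fibre. \qed

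\subsection{Full faithfulness}\label{ssff}
Let $g:C\to C'$ be a morphism. Its entries lie in all $R_\gamma$ for a fine fan, so it maps $\cE_\gamma$ into $\cE'_\gamma$. By \eqref{growth} it does not increase degrees. Thus $\Sol$ is a functor.

Conversely, let $\phi:\Sol(C)\to\Sol(C')$ be a morphism of Stokes data. A basis of $\Sol(C)$ forms an invertible meromorphic matrix. So there is a unique meromorphic matrix $g$ on $T$ with $\phi(f)=gf$ for all $f\in\Sol(C)$, and it satisfies \eqref{gauge}. Take a fan adapted to both systems. Near each corner, $g$ is the matrix of $\phi:\cE_\gamma\to\cE'_\gamma$ in the frames $b,b'$. By Lemmas \ref{maps}(i) and \ref{moderate} its entries lie in $R_\gamma$. By Lemma \ref{rational} it is rational. Hence $\Sol$ is fully faithful.

\section{The inverse problem}\label{secinverse}

Fix a Stokes datum $(V,(\cE_\gamma))$ of rank $N$, and let $X$ be the toric variety of its fan. Put $\cN_\gamma=\cN(\cE_\gamma)$. We regard the sections of all these sheaves on an open set $\Omega\subseteq X$ as meromorphic sections of $\pi^*V$ on $\Omega\cap T$. Let $\mathcal{M}_X$ be the sheaf of meromorphic functions on $X$.

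\subsection{Gluing}\label{ssglue}
Let $\omega=\gamma\cap\gamma'$ be a wall with normal $\mu$. Apply Lemma \ref{maps}(ii) to the identity of $V$, in both directions. It shows that $\mathcal{M}_X\cN_\gamma=\mathcal{M}_X\cN_{\gamma'}$ on $U_\omega$. It also shows that $\cN_\gamma=\cN_{\gamma'}$ wherever the value of $x^\mu$ does not give an exceptional fibre. Using chains of adjacent chambers and Lemma \ref{frames}, we see that the $\mathcal{M}_X\cN_\gamma$ glue to a $\Lambda$-equivariant locally free $\mathcal{M}_X$-module $\mathcal{V}$ of rank $N$.

Choose $u_0\in E$ such that $|c|\neq|q|^{\langle\mu,u_0\rangle}$ whenever $\{x^\mu=c\}$ lies over an exceptional fibre. This excludes countably many hyperplanes. Let $K_\gamma$ be the closure in $X$ of
\[
\{x\in T\mid u(x)\in u_0+\gamma\}.
\]
It is a closed polydisc in $U_\gamma$, and the $K_\gamma$ cover $X$.

Let $p\in K_\gamma\cap K_{\gamma'}$, and let $\mu\in P$ vanish on $\gamma\cap\gamma'$. Each of $\pm\mu$ is the sum of an element of $P$ that is nonnegative on $\gamma$ and one that is nonnegative on $\gamma'$. Hence $|x^\mu(p)|=|q|^{\langle\mu,u_0\rangle}$. Apply this to the walls in a chain from $\gamma$ to $\gamma'$ of chambers containing $\gamma\cap\gamma'$. We find that $\cN_\gamma=\cN_{\gamma'}$ near $p$. Thus there is a locally free $\cO_X(*D)$-submodule $\cN\subset\mathcal{V}$ which equals $\cN_\gamma$ near $K_\gamma$ for every $\gamma$.

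\subsection{A coherent lattice}\label{sslattice}
To apply GAGA we need the following result.

\begin{prop}\label{lattice}
There is a coherent $\cO_X$-submodule $\mathcal{L}\subset\cN$ with $\mathcal{L}(*D)=\cN$.
\end{prop}
\begin{proof}
Let $D_\rho$ be the component of $D$ belonging to a ray $\rho$ of the fan. Choose a nonzero $\nu\in\Lambda\cap\rho$ such that \eqref{standard} holds at $\nu$ for chosen standard frames of all the bundles $\gr_Q\cE_\gamma$. Put $\sigma=\sigma_\nu$. In a chart $U_\gamma$ with $\gamma\supseteq\rho$, let $z$ be the coordinate that defines $D_\rho$. Then $\sigma z=q^az$, where $a>0$ does not depend on $\gamma$, and $\sigma$ fixes the other coordinates. Call a function $y=cx^\lambda$ on $T$ a {\it normalized monomial} if $|q|^a<|c|\leq1$.

For $p\in D_\rho$ let $\wh{\mathcal{V}}_p$ be the completion of $\mathcal{V}_p$ with respect to the order of vanishing along $D_\rho$. It is a vector space over $k_p((z))$, where $k_p$ is the field of germs at $p$ of meromorphic functions on $D_\rho$. The operator $\sigma$ acts on it $k_p$-linearly. For a normalized monomial $y$, let $W_y$ be the space of vectors killed by a power of $y^{-1}\sigma-1$. Let $L_{\rho,p}$ be the module over the valuation ring $k_p[[z]]$ generated by all the $W_y$. This definition does not depend on the chart.

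We now compute $L_{\rho,p}$ uniformly in $p$. Let $\gamma\supseteq\rho$, and take the basis $e$ of Lemma \ref{frames} on an open polydisc $\Delta\supset K_\gamma$. Let $k$ be the field of meromorphic functions on $\Delta\cap D_\rho$. After a constant change of basis in each block, $\sigma$ has a triangular matrix over $k((z))$ with diagonal entries $y_i=c_ix^{\lambda_i}$. After multiplying the basis vectors $e_i$ by powers of $z$, the $y_i$ are normalized.

Let $y$ be normalized. On the $i$th graded piece $k((z))$ of the triangular form, $y^{-1}\sigma-1$ acts as $(y_i/y)\sigma-1$. There are three cases.
\begin{itemize}
\item If $y_i/y$ has nonzero degree in $z$, the operator is inverted by a geometric series.
\item If $y_i/y$ has degree zero and $y_i\neq y$, the operator multiplies $z^j$ by $q^{aj}y_i/y-1$. This is nonzero by the normalization, so the operator is bijective.
\item If $y_i=y$, the operator is zero on $k$ and bijective on the series without constant term.
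\end{itemize}
The property that an operator is the direct sum of a nilpotent and a bijective operator is preserved by extensions, and taking the nilpotent part is exact. Hence the generalized kernel of $y^{-1}\sigma-1$ on $k((z))^N$ has a $k$-basis of vectors
\[
w_i\in e_i+\sum_{j<i}k((z))e_j,\qquad y_i=y.
\]
The same computation over $k_p\supseteq k$ gives the same dimensions. Therefore $w_1,\ldots,w_N$ is a basis of $L_{\rho,p}$ for every $p\in\Delta\cap D_\rho$.

Truncate the matrix that converts $e$-coordinates into $w$-coordinates at a high power of $z$. This gives an invertible meromorphic matrix $h_\rho$ on $\Delta$ such that, for all these $p$, a germ $ef$ lies in $L_{\rho,p}$ if and only if $h_\rho f$ has no pole along $D_\rho$.

Let $\mathcal{L}$ be the sheaf of sections of $\cN$ whose germs lie in $L_{\rho,p}$ for all $\rho$ and all $p\in D_\rho$. Near a point of $K_\gamma$ it lies between $(x_1\cdots x_n)^{l}\cO_X^N$ and $(x_1\cdots x_n)^{-l}\cO_X^N$ for some $l$. Locally we can clear the denominators of each $h_\rho$. The conditions on a section $(x_1\cdots x_n)^{-l}f$ then say that certain holomorphic linear expressions in $f$ are divisible by fixed powers of the coordinates. So $\mathcal{L}$ is locally the kernel of a morphism of coherent sheaves, and $\mathcal{L}(*D)=\cN$.
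\end{proof}

\subsection{Algebraization}\label{ssalg}
\noindent
{\bf Proof of Theorem \ref{THM3}.}
By Subsection \ref{ssff} it remains to prove (ii). By GAGA the sheaf $\mathcal{L}$ is algebraic. Its restriction to $T$ is a vector bundle. This bundle is trivial, because finitely generated projective modules over a Laurent polynomial ring over a field are free \cite{Sw}. An algebraic frame $b$ of it is a global basis of $\cN$ over $\cO_X(*D)$, and hence of $\mathcal{V}$ over $\mathcal{M}_X$.

Define $C_\nu$ by $\sigma_\nu b=bC_\nu$. Since $\mathcal{V}$ is equivariant, $C_\nu$ is meromorphic on $X$, hence rational. So $C$ is a system, and $f\mapsto bf$ identifies $\Sol(C)$ with $V$.

At the corner of $\gamma$, the frame $b$ is a basis of the stalk of $\cN_\gamma$, and this stalk is $\Lambda$-stable. Hence $C_\nu\in\GL_N(R_\gamma)$. Write the basis of Lemma \ref{frames} as $e=b\Psi_\gamma$. Then $\Psi_\gamma$ has the properties listed in Theorem \ref{THM1}. Thus the fan is adapted to $C$, and the construction of Subsection \ref{ssbundles} returns $\cE_\gamma$ with its given filtration.

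Finally, at any point of $T$ each of $b$ and $\sigma_\nu b$ is a frame of one of the bundles $\pi^*\cE_\gamma$. All these bundles agree away from the exceptional fibres. Hence $C_\nu$ is holomorphic and invertible there. \qed

\section{Connection cocycles and holonomic modules}\label{secappl}

\subsection{Regular systems}
\noindent
{\bf Proof of Corollary \ref{CORreg}.}
By Theorem \ref{THM1}, $H_\gamma=R_\gamma\otimes W$ with $W$ a nonresonant representation of a sublattice $\Lambda'$ of finite index. For $\nu\in\Lambda$ the $\Lambda'$-module $\sigma_\nu W$ has the same spectrum as $W$. So its projection to $x^\mu W$ vanishes for $\mu\neq0$, and $\sigma_\nu W=W$. This gives \eqref{free}, which extends $\Psi_\gamma$ to $T$. Properties (1) and (2) are immediate. Since $b\Psi_\gamma$ is a standard frame of $\cE_\gamma$, property (3) is condition (a) of Definition \ref{defStokes}.

Conversely, fix a chamber $\gamma_0$. Let $\cE_{\gamma_0}$ be the bundle with a frame $e_{\gamma_0}$ satisfying $e_{\gamma_0}(q^\nu x)=e_{\gamma_0}(x)B_{\gamma_0}(\nu)$. By (2), $e_\gamma=e_{\gamma_0}M_{\gamma_0\gamma}$ is a standard frame of a pure bundle $\cE_\gamma$ of slope zero with the same rational sections. By (1) and (3) these bundles form a Stokes datum. Take $b$ and $C$ as in Subsection \ref{ssalg}, and define $\Psi_\gamma$ by $e_\gamma=b\Psi_\gamma$. This realizes the given data.

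If $(C',\Psi'_\gamma)$ is another realization, then $g=\Psi'_\gamma\Psi_\gamma^{-1}$ does not depend on $\gamma$ and satisfies \eqref{gauge}. It is rational by Lemma \ref{rational}. \qed

\medskip
\noindent
{\bf Proof of Corollary \ref{CORYB}.}
Take a fan refining the Weyl chambers. For $\gamma\subseteq wE_+$ and $\gamma'\subseteq w'E_+$ put $B_\gamma(\nu)=B(w^{-1}\nu)$ and $M_{\gamma\gamma'}=(M^w)^{-1}M^{w'}$. Conditions (1)--(3) of Corollary \ref{CORreg} hold, because $(M^w)^{-1}M^{ws_i}=M^{s_i}(w^{-1}x)$. The preceding proof gives a system $C$ and a matrix $\Psi$ with $\Psi_\gamma=\Psi M^w$ for $\gamma\subseteq wE_+$.

Both $b$ and $e_\gamma$ are bases of $\cN_\gamma$ near the compact set $K_\gamma$. Hence $(\Psi M^w)^{\pm1}$ are holomorphic and of size $e^{O(1+|u(x)|)}$ for $u(x)\in u_0+wE_+$. In particular $\Psi$ is asymptotically free. For all $v\in W_0$,
\[
C_w(x)=(\Psi M^v)(x)\,\bigl((\Psi M^{w^{-1}v})(w^{-1}x)\bigr)^{-1}.
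\]
So $C_w$ is meromorphic at every corner. It satisfies \eqref{gauge} as a map from the system $\nu\mapsto C_{w^{-1}\nu}(w^{-1}x)$ to $C$. By Lemma \ref{rational} it is rational.

Let $\Psi'$ be another such matrix, with rational matrices $C'_\nu,C'_w$, and put $g=\Psi'\Psi^{-1}$. Then $g$ satisfies \eqref{gauge} and is meromorphic at the corners of the chambers in $E_+$. The identity $g(x)=C'_w(x)g(w^{-1}x)C_w(x)^{-1}$ shows that it is meromorphic at the other corners too. Hence $g$ is rational. \qed

\subsection{Holonomic modules}
\noindent
{\bf Proof of Theorem \ref{THM4}.}
{\bf (i)} The monomials have distinct eigencharacters under $\Lambda$, so $0$ and $\C[T]$ are the only stable ideals of $\C[T]$. As in Lemma \ref{sub}, a $\mathcal{D}$-module that is finitely generated over $\C[T]$ is projective, hence free by \cite{Sw}. It is therefore given by a system with all $C_\nu\in\GL_N(\C[T])$.

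The ideal of denominators of a rational morphism between two such systems is stable, so the morphism has entries in $\C[T]$. These modules thus form a full subcategory of the category of systems. For such a system every $\cE_\gamma$ is the sheaf of holomorphic solutions. Conversely, a Stokes datum without exceptional fibres comes from such a system by Theorem \ref{THM3}(ii).

{\bf (ii)} We use the method of Bieri and Strebel \cite{BS}, which was developed for crossed products by Brookes and Groves \cite{BrG}. Let $\Gamma=P\oplus\Lambda$ with its symplectic form. The algebra $\mathcal{D}$ has a basis $Y^\delta$ ($\delta\in\Gamma$) with $Y^\delta Y^{\delta'}\in\C^*Y^{\delta+\delta'}$.

Let $h\neq0$ be an element of a holonomic module. For a sublattice $\Gamma'\subseteq\Gamma$ of rank $n+1$, the bound on the Gelfand-Kirillov dimension gives a linear relation among the $Y^\delta h$ with $\delta\in\Gamma'$. Call $\ell\in\mathrm{Hom}(\Gamma,\mathbb{R})$ {\it good} for a finite set of relations if, in one of them, $\ell$ attains its maximum at a single exponent. Multiplying that relation by a monomial then gives
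\begin{equation}\label{reduce}
h=\sum_\delta c_\delta Y^\delta h,\qquad\ell(\delta)<0\hbox{ whenever }c_\delta\neq0 .
\end{equation}

Let $S\subseteq\mathrm{Hom}(\Gamma,\mathbb{R})$ be a rational subspace of dimension $>n$. Choose $\Gamma'$ mapping injectively to the dual of $S$. The resulting relation makes all $\ell\in S$ good, except those in finitely many proper rational subspaces of $S$. By descending induction there is a finite set of relations for which all $\ell$ are good outside finitely many rational subspaces of dimension $\leq n$. Do this for finitely many generators $h$ of the given modules.

Every $n$-dimensional subspace of a complex symplectic space of dimension $2n$ has a Lagrangian complement. Indeed, the subspaces without one form a closed $\mathrm{Sp}_{2n}$-stable subset of the Grassmannian. If it were nonempty it would contain a subspace fixed by a Borel subgroup. Such a subspace is Lagrangian, and so has a Lagrangian complement.

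The Lagrangian Grassmannian is irreducible and its rational points are dense. Hence there is a primitive Lagrangian sublattice $P'\subset\Gamma$ such that every $\ell\neq0$ vanishing on $P'$ is good for all our generators.

Give $(\Gamma/P')\otimes\mathbb{R}$ a Euclidean norm, and write $\overline\eta$ for the class of $\eta\in\Gamma$. By compactness of the unit sphere there are $\varepsilon,c>0$ with the following property. For each unit functional $\ell$ on this space there is a relation \eqref{reduce} in which all $\delta$ satisfy $\ell(\delta)\leq-\varepsilon$ and $|\overline\delta|\leq c$. Take for $\ell$ the scalar product with $\overline\eta/|\overline\eta|$. Then $Y^\eta h$ is a linear combination of elements $Y^{\eta+\delta}h$ with
\[
|\overline\eta+\overline\delta|^2\leq|\overline\eta|^2-2\varepsilon|\overline\eta|+c^2 .
\]
The right hand side is at most $|\overline\eta|^2-1$ when $|\overline\eta|$ is large. So $\mathcal{D}h$ is spanned by the $Y^\eta h$ with $\overline\eta$ in a finite set. It is therefore finitely generated over the subalgebra spanned by the $Y^\delta$ with $\delta\in P'$. An element of $\mathrm{Sp}_{2n}(\Z)$ carries $P$ to $P'$, which completes the proof. \qed

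\end{document}
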